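\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{proof}[1][Proof]
{\begin{trivlist}\item[]{\bf #1.}}{\hspace*{\fill}$\Box$\end{trivlist}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf{1}}

\begin{document}

\title{Dispersive estimates for axisymmetric flows without swirl\\
at all Reynolds numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove decay estimates for the axisymmetric Navier-Stokes and Euler
equations without swirl which are scale invariant, global in time, and
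independent of the viscosity. If the vorticity is non-negative with
circulation $M$, the kinetic energy in a ball of radius $L$ centered on
the axis has time integral at most $CML^3$, even for vortex filament
data. The reason is that the velocity potential on the axis is a
subsolution of a Hamilton-Jacobi equation. It follows that all the
vorticity leaves every bounded set: for data of impulse $\cI$ supported
in $\{z\ge0\}$, the circulation remaining below height $a$ at time $t$
is at most $32a^2/t+8(\cI/t)^{1/2}$, however large the initial
circulation is. For vorticities of arbitrary sign, we show that the
local energy decays in time average, at an algebraic rate which depends
only on the total variation of the vorticity.
\end{abstract}

\section{Introduction}\label{sec1}

Axisymmetric flows without swirl have been known to be globally regular
since the work of Ladyzhenskaya \cite{La} and Ukhovskii \& Yudovich
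\cite{UY}. Gallay \& \v Sver\'ak \cite{GS1} built a scale invariant
theory for them, in which the size of a solution is its absolute
circulation $M$, and proved that every solution with finite $M$ tends to
zero as $t\to\infty$. That decay is a viscous effect. The bounds of
\cite{GS1} deteriorate with the Reynolds number $M/\nu$, and nothing
remains of them when $\nu=0$. On the other hand, the regime of interest
for vortex rings is $M/\nu\gg1$, where precise results are available for
special data, such as a circular filament \cite{GS3} or a thin inviscid
ring \cite{GJZ}.

The purpose of this paper is to show that there is a second mechanism of
decay, which acts on all solutions and does not need viscosity. A vortex
ring propels itself, and so cannot stay where it is. We turn this
observation into a priori estimates, similar to the Morawetz estimates
for dispersive equations \cite{Mo}. They have no counterpart in the
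plane, where every radial vortex is a steady Euler flow.

We use cylindrical coordinates and write $u=u_re_r+u_ze_z$ for the
velocity and $\omega=\partial_zu_r-\partial_ru_z$ for the vorticity. As
in \cite{GS1}, the half-plane $\Omega=\{x=(r,z)\,|\,r>0\}$ carries the
measure $\dd x=\dd r\dd z$. Volume in $\R^3$ is denoted by $\dd X$. For
a viscosity $\nu\ge0$, the vorticity equation is
\begin{equation}\label{omeq}
 \partial_t\omega+\partial_r(u_r\omega)+\partial_z(u_z\omega)
 \,=\,\nu\Bigl(\partial_r^2+\partial_z^2+\frac1r\partial_r-\frac1{r^2}
 \Bigr)\omega\,.
\end{equation}
The velocity is given by $u_r=-\partial_z\psi/r$ and
$u_z=\partial_r\psi/r$, where the stream function solves
$-\cA\psi=r\omega$ with $\cA=\partial_r^2-r^{-1}\partial_r+\partial_z^2$.
We set $\eta=\omega/r$.

We call a solution of \eqref{omeq} {\em admissible} in the following two
cases.
\begin{itemize}
\item $\nu>0$, and $\omega\in C^0((0,\infty),L^1(\Omega)\cap
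L^\infty(\Omega))$ is a mild solution for positive times which is
bounded in $L^1(\Omega)$. Such solutions are smooth in
$\R^3\times(0,\infty)$, see \cite[Remark~4.6]{GS1}.
\item $\nu=0$, and $\omega$ is the global solution of \cite{UY} with
$\eta(0)$ bounded and compactly supported.
\end{itemize}
In both cases we put $M=\sup_{t>0}\|\omega(t)\|_{L^1(\Omega)}$. The
first class contains all solutions constructed in \cite{GS1}, and the
vortex filament solutions of \cite{FS,GS2}. A non-negative solution is
said to have {\em initial vorticity} $\omega_0$, a finite measure on
$\Omega$, if $\int g\,\omega(t)\dd x\to\int g\dd\omega_0$ as $t\to0$ for
all bounded continuous $g$. This is automatic if
$\omega(t)\rightharpoonup\omega_0$ and $M\le\omega_0(\Omega)$.

For $a\in\R$, let $B(a,L)\subset\R^3$ be the ball of radius $L$ centered
at the point of height $a$ on the axis. Our main object is the function
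\begin{equation}\label{phidef}
 \phi(a,t)\,=\,\frac12\int_\Omega(1-\mu_a)\,\omega(t)\dd x\,,\qquad
 \mu_a=\frac{z-a}{\rho_a}\,,\quad \rho_a=\sqrt{r^2+(z-a)^2}\,,
\end{equation}
which is defined at $t=0$ by using $\omega_0$. It is the potential of
the velocity on the axis, in the sense that
$\partial_a\phi=u_z(0,a,t)$. If $\omega\ge0$, then
\begin{equation}\label{behind}
 \frac12\int_{\{z\le a\}}\omega(t)\dd x\,\le\,\phi(a,t)\,\le\,M\,.
\end{equation}
Unless otherwise stated, $C$ denotes a universal constant. In particular
$C$ never depends on $\nu$. Here is our first main result.

\begin{thm}\label{main1}
Let $\omega$ be a non-negative admissible solution with initial
vorticity $\omega_0$. For all $a\in\R$, $L>0$ and $s\ge0$,
\begin{equation}\label{morawetz}
 \int_s^\infty\biggl(\int_\Omega\frac{\omega\,\psi}{\rho_a^3}\dd x
 +u_z(0,a,t)^2+\frac1{L^3}\int_{B(a,L)}|u|^2\dd X\biggr)\dd t
 \,\le\,C\phi(a,s)\,\le\,CM\,.
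\end{equation}
If $\nu=0$, the time integral of the first term is at least
$\frac25\phi(a,s)$.
\end{thm}

Estimate \eqref{morawetz} is linear in the circulation and does not
involve the energy, which may be infinite. For a filament, the energy at
a given diffusive stage grows like $|\log\nu|$ as $\nu\to0$, but so does
the speed of the ring, and \eqref{morawetz} says that the two effects
compensate for all non-negative data. Our second result describes where
the vorticity goes.

\begin{thm}\label{main2}
Under the assumptions of Theorem~\ref{main1}, for all $a\in\R$ and $t>0$,
\begin{equation}\label{hopflax}
 \phi(a,t)\,\le\,\inf_{b\in\R}\Bigl(\phi(b,0)+\frac{8(a-b)^2}{t}\Bigr)\,.
\end{equation}
i) If $\omega_0$ is supported in $\{z\ge0\}$ and has finite impulse
$\cI=\int r^2\dd\omega_0$, then
\begin{equation}\label{escape}
 \int_{\{z\le a\}}\omega(t)\dd x\,\le\,2\phi(a,t)\,\le\,
 \frac{32\,a^2}{t}+8\sqrt{\frac{\cI}{t}}\,.
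\end{equation}
ii) If $\int r^2\omega(t)\dd x\le\cI$ for all $t>0$, then for every
$\lambda\ge0$
\begin{equation}\label{burgers}
 \int_{\{z\le\lambda\sqrt t\}}\omega(t)\dd x\,\le\,\frac{\lambda^2}{2}+o(1)
 \qquad\hbox{as }t\to\infty\,,
\end{equation}
where $o(1)$ depends only on $\lambda$, $\omega_0$, $M$, $\cI$. Without
any assumption on the impulse, the same holds with $16\lambda^2$ in
place of $\lambda^2/2$.
\end{thm}

The impulse is conserved for the inviscid solutions above, and for
viscous solutions with non-negative data in $L^1(\Omega)$
\cite[Lemma~6.4]{GS1}. For such data the hypothesis in ii) therefore
only concerns $\omega_0$.

\begin{cor}\label{cor1}
Let $\omega_0\ge0$, with $\omega_0/r$ bounded and compactly supported.
For every $L>0$ there is a constant $C_0=C_0(\omega_0,L)$ such that, for
all $\nu\ge0$ and $t\ge1$,
\[
 \int_{\{\rho_0<L\}}\omega(t)\dd x+\|u(t)\|_{L^\infty(B(0,L))}^2
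 \,\le\,C_0\,t^{-1/2}\,.
\]
\end{cor}

We comment on three features of these statements. The first is {\em
universality}. The right-hand side of \eqref{escape} contains neither
the viscosity nor the circulation, so that it survives the limits
$\nu\to0$ and $M\to\infty$. For the Euler equations, it shows that no
part of the vorticity stays behind. This is not obvious, because rings
do shed slow filaments \cite{CJ2,GJZ}. By \eqref{burgers}, all but an
amount $\delta$ of the circulation, filaments included, eventually lies
beyond $z=\sqrt{\delta t}$.

The second is {\em sharpness}. Equation \eqref{omeq} is invariant under
\[
 \omega(x,t)\mapsto\kappa\ell^{-2}\omega(x/\ell,\kappa t/\ell^2)\,,
 \qquad\nu\mapsto\kappa\nu\,,
\]
and so are \eqref{morawetz}, \eqref{hopflax} and \eqref{escape}. When
$\nu=0$, the first inequality in \eqref{morawetz} is an equivalence.
Moreover, by rescaling one nonzero Euler solution we obtain, for any
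$\cI$ and $t$, a solution with $\phi(0,t)=c\,(\cI/t)^{1/2}$, where $c>0$
is fixed. So the bound on $\phi$ in \eqref{escape} is optimal, up to a
constant, for $0\le a\le(\cI t)^{1/4}$. The value $\lambda^2/2$ in
\eqref{burgers} is the mass of the Burgers rarefaction wave $z/t$ on
$[0,\lambda\sqrt t]$.

The third is the {\em mechanism}. The weight $\mu_a$ is the stream
function of a point source, hence $\cA\mu_a=0$, and viscosity acts on
$\phi$ only by absorbing vorticity on the axis. The inviscid part of
$-\partial_t\phi$ is the Bernoulli function on the axis. It is a
quadratic form in $\omega$, and we show that its kernel is pointwise
positive. This leads to the inequality
\[
 \partial_t\phi+\frac1{32}(\partial_a\phi)^2\,\le\,0\,,
\]
for which \eqref{hopflax} is the Hopf-Lax bound.

If the vorticity changes sign, $\phi$ is no longer monotone. The local
energy still decays, which is our third main result.

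\begin{thm}\label{main3}
Let $\omega$ be any admissible solution. For all $a\in\R$ and $L,T>0$,
\begin{equation}\label{anysign}
 \int_0^T\!\!\int_{B(a,L)}|u|^2\dd X\dd t\,\le\,
 CML^3\,(1+\tau)^{5/6}\log(2+\tau)\,,\qquad \tau=\frac{MT}{L^2}\,.
\end{equation}
\end{thm}

Thus the mean energy in the ball is $O(M^2L\,\tau^{-1/6}\log\tau)$ for
large $\tau$. Every flow evacuates a ball of radius $L$ on the inertial
time scale $L^2/M$, whatever its sign, its energy and its Reynolds
number. In addition, any family of solutions with bounded $M$ is bounded
in $L^2_{\rm loc}(\R^3\times[0,\infty))$, and its weak limits as
$\nu\to0$ satisfy \eqref{anysign}.

The closest earlier estimate we know of is due to Chae \& Imanuvilov
\cite{CI}. It bounds $u_r/r$ in a weighted space-time $L^2$ norm, on
finite time intervals, in terms of the energy and the circulation.
Proposition~\ref{Kprop} uses their multiplier, a function of $z$ alone.
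The underlying identity (Lemma~\ref{kelvin}) is classical. Monotone
moments are also the basis of the results on anti-parallel flows in
\cite{CJ1,EY,CFQ}, where vorticity escapes in the radial direction. In
the half-plane, the propagation of non-negative vorticity was studied in
\cite{ISG,ILN}. Symmetrizing the Biot-Savart kernel is a standard
device, see \cite{De,ISG}. To our knowledge, the positivity in
Lemma~\ref{key}, the Hamilton-Jacobi inequality, and the three theorems
are new.

Our results do not give a complete description of the dynamics. We do
not prove that the escaping vorticity resolves into traveling rings, nor
that equality can occur in \eqref{burgers}, and we do not expect the
exponent $5/6$ in \eqref{anysign} to be optimal. Flows with swirl are
not covered.

Section~\ref{sec2} contains the inequalities for the Biot-Savart law on
which everything rests. In Section~\ref{sec3} we combine them with the
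vorticity equation and prove Theorem~\ref{main1}. The other statements
are proved in Section~\ref{sec4}.

\section{Positivity properties of the Biot-Savart law}\label{sec2}

In this section $f\in L^1(\Omega)\cap L^\infty(\Omega)$ is a given
vorticity, with stream function $\psi[f]=\int G(\cdot,y)f(y)\dd y$ and
velocity $u[f]$. For $x=(r,z)$ and $y=(\bar r,\bar z)$, let
\[
 D^2=r^2+\bar r^2-2r\bar r\cos\vartheta+(z-\bar z)^2\,,\qquad
 \langle g\rangle=\frac2\pi\int_0^\pi g(\vartheta)\sin^2\vartheta\dd\vartheta\,.
\]
Thus $D$ is the distance in $\R^3$ between two points of the circles
defined by $x$ and $y$, and $\langle1\rangle=1$. The kernel is
\begin{equation}\label{Gdef}
 G(x,y)\,=\,\frac{r\bar r}{2\pi}\int_0^\pi\frac{\cos\vartheta}{D}\dd\vartheta
 \,=\,\frac{\sqrt{r\bar r}}{2\pi}\,F\Bigl(\frac{|x-y|^2}{r\bar r}\Bigr)
 \,=\,\frac{r^2\bar r^2}{4}\,\langle D^{-3}\rangle\,,
\end{equation}
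where the last form is obtained by integrating by parts in $\vartheta$.
We borrow the following facts from \cite[Section~2]{GS1}. The function
$sF'(s)$ is bounded on $(0,\infty)$, and
\begin{gather}
 r^{-1}|\nabla_xG(x,y)|\le C|x-y|^{-1}\,,\qquad
 \|u[f]\|_{L^4(\Omega)}\le C\|f\|_{L^{4/3}(\Omega)}\,,\label{BS1}\\
 \|u[f]\|_{L^\infty}\le C\|f\|_{L^1}^{1/3}\|f\|_{L^4}^{2/3}\,,\qquad
 \|u[f]\|_{L^\infty}\le C\|rf\|_{L^1}^{1/2}\|f/r\|_{L^\infty}^{1/2}\,.\label{BS2}
\end{gather}
For $a\in\R$ we introduce the quantities
\begin{gather*}
 W[f](a)=u_z[f](0,a)=\frac12\int_\Omega\frac{r^2f}{\rho_a^3}\dd x\,,\qquad
 \cN[f](a)=\int_\Omega\frac{f\,\psi[f]}{\rho_a^3}\dd x\,,\\
 \cB[f](a)=\frac12\int_\Omega f\,u[f]\cdot\nabla\mu_a\dd x\,,\qquad
 \cK[f]=\int_\Omega f\,u_z[f]\dd x\,.
\end{gather*}
The integrals converge absolutely, because $u[f]$ is bounded,
$|\psi[f]|\le r^2\|u[f]\|_{L^\infty}$, and $f/\rho_a\in L^1(\Omega)$.

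\subsection{Non-negative vorticities}

\begin{lem}\label{key}
If $f\ge0$, then for all $a\in\R$
\begin{equation}\label{keyineq}
 \frac1{32}\,W[f]^2\,\le\,\frac14\,\cN[f]\,\le\,\cB[f]\,\le\,\frac52\,\cN[f]\,.
\end{equation}
Moreover $\cB[f_1]\le\cB[f_2]$ if $0\le f_1\le f_2$.
\end{lem}

\begin{proof}
Write $\rho=\rho_a(x)$ and $\bar\rho=\rho_a(y)$, and let
$\rho\partial_\rho=r\partial_r+(z-a)\partial_z$. Since
$\nabla\mu_a=\rho^{-3}(-r(z-a),r^2)$, we have
\[
 u\cdot\nabla\mu_a\,=\,\rho^{-3}\,\rho\partial_\rho\psi\,.
\]
In polar coordinates centered at $(0,a)$ one has
$D^2=\rho^2+\bar\rho^2-2c\rho\bar\rho$, where $c\in[-1,1]$ depends only
on the angles. Hence $\rho\partial_\rho D^2=D^2+\rho^2-\bar\rho^2$, and
the last formula in \eqref{Gdef} gives
\[
 \rho\partial_\rho G\,=\,\frac{r^2\bar r^2}{8}\,
 \bigl\langle D^{-3}-3(\rho^2-\bar\rho^2)D^{-5}\bigr\rangle\,.
\]
The double integral defining $\cB[f]$ converges absolutely by
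\eqref{BS1}. Symmetrizing it in $(x,y)$, and doing the same for
$\cN[f]$, we find
\begin{align}
 \cB[f]&=\frac1{32}\iint f(x)f(y)\,\frac{r^2\bar r^2}{\rho^3\bar\rho^3}
 \Bigl\langle\frac{\rho^3+\bar\rho^3}{D^3}
 +\frac{3(\rho^2-\bar\rho^2)(\rho^3-\bar\rho^3)}{D^5}\Bigr\rangle\dd x\dd y\,,
 \label{Bkernel}\\
 \cN[f]&=\frac1{8}\iint f(x)f(y)\,\frac{r^2\bar r^2}{\rho^3\bar\rho^3}
 \Bigl\langle\frac{\rho^3+\bar\rho^3}{D^3}\Bigr\rangle\dd x\dd y\,.\nonumber
\end{align}
Both terms in \eqref{Bkernel} are non-negative. This proves that
$\cB\ge\cN/4$ and that $\cB$ is monotone in $f$. As
$|\rho-\bar\rho|\le D$, we also have
\[
 (\rho^2-\bar\rho^2)(\rho^3-\bar\rho^3)\le
 D^2(\rho+\bar\rho)(\rho^2+\rho\bar\rho+\bar\rho^2)\le3D^2(\rho^3+\bar\rho^3)\,,
\]
so that $\cB\le10\,\cN/4$. Finally
$D^3\le(\rho+\bar\rho)^3\le4(\rho^3+\bar\rho^3)$, which gives
$\cN\ge(2W)^2/32$.
\end{proof}

\begin{lem}\label{local}
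If $f\ge0$, then $\int_{B(a,L)}|u[f]|^2\dd X\le CL^3\cN[f](a)$ for all
$a\in\R$ and $L>0$.
\end{lem}

\begin{proof}
Split $f=f_1+f_2$, with $f_1=f\1_{\{\rho_a<2L\}}$. As $G\ge0$,
\[
 \int_{\R^3}|u[f_1]|^2\dd X=2\pi\int_\Omega f_1\psi[f_1]\dd x
 \le2\pi(2L)^3\cN[f](a)\,.
\]
If $\rho_a(x)\le L$ and $\bar\rho=\rho_a(y)\ge2L$, then
$D\ge\bar\rho/2\ge r$. Since $|\nabla_xD|\le1$, we get
\[
 r^{-1}|\nabla_xG|\le\frac{\bar r^2}{4}\langle2D^{-3}+3rD^{-4}\rangle
 \le10\,\bar r^2\bar\rho^{-3}\,.
\]
Therefore
\begin{equation}\label{far}
 |u[f_2]|\,\le\,20\,W[f_2](a)\quad\hbox{in }B(a,L)\,.
\end{equation}
We conclude using $W[f_2]^2\le W[f]^2\le8\,\cN[f]$.
\end{proof}

The constant $1/32$ in \eqref{keyineq} can be replaced by almost $1/2$
after averaging in $a$. To see this we need the following lemma, in
which $f$ may have any sign.

\begin{lem}\label{kelvin}
One has
\begin{equation}\label{Kineq}
 \int_\R\cB[f]\dd a\,=\,\cK[f]\,\ge\,\int_\Omega\frac{u_r[f]^2}{r}\dd x
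 +\frac12\int_\R W[f]^2\dd a\,.
\end{equation}
\end{lem}

\begin{proof}
The equality follows from Fubini's theorem, since
$\int|\nabla\mu_a|\dd a\le4$ and $\int\nabla\mu_a\dd a=(0,2)$. If
$f\in C_c^\infty(\Omega)$, the incompressibility condition gives
\[
 fu_z=\partial_z(u_ru_z)+\frac12\partial_r(u_r^2-u_z^2)+\frac{u_r^2}{r}\,.
\]
As $u=O(|x|^{-3})$ at infinity, integration over $\Omega$ yields
\eqref{Kineq} with equality. In general we approximate $f$ in
$L^1\cap L^4$. The velocities converge uniformly by \eqref{BS2}, so
$\cK$ converges, and Fatou's lemma applies.
\end{proof}

\begin{lem}\label{window}
Let $f\ge0$, $0<\eps<1/2$, $\ell>0$, $J=[a-\ell,a+\ell]$, and
\[
 m=\int_Qf\dd x\,,\qquad Q=\{r<\eps^2\ell\,,\ |z-a|<(1-\eps)\ell\}\,.
\]
Then, with $\kappa_\eps=(1-\eps^2/2)^2/(1+10\eps^2)$,
\begin{align}
 \frac1{2\ell}\int_J\cB[f]\dd b\,&\ge\,\frac{\kappa_\eps}{2}
 \Bigl(\frac m{2\ell}\Bigr)^2\,,\label{win1}\\
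 \int_JW[f]\dd b\,&\le\,m+\int_{\{||z-a|-\ell|\le\eps\ell\}}f\dd x
 +\frac{\|r^2f\|_{L^1}}{\eps^4\ell^2}+\eps^2\|f\|_{L^1}\,.\label{win2}
\end{align}
\end{lem}

\begin{proof}
The weight $w(x)=\frac12r^2\int_J\rho_b^{-3}\dd b$ takes values in
$[0,1]$, because $\frac12r^2\int_\R\rho_b^{-3}\dd b=1$. We use the
elementary bound
\begin{equation}\label{tail}
 \frac{r^2}{2}\int_d^\infty\frac{\dd s}{(r^2+s^2)^{3/2}}
 =\frac12\Bigl(1-\frac d{\sqrt{r^2+d^2}}\Bigr)\le\frac{r^2}{4d^2}\,,\qquad d>0\,.
\end{equation}
It shows that $w\ge1-\eps^2/2$ on $Q$, and that $w\le\eps^2/4$ if
$r<\eps^2\ell$ and $|z-a|>(1+\eps)\ell$. Since
$\int_JW[f]\dd b=\int wf\dd x$, we obtain \eqref{win2} by applying
Chebyshev's inequality in the region $r\ge\eps^2\ell$.

Now let $g=f\1_Q$. On $Q$ we have $1-w\le\eps^2w$, hence
$\int_{J^c}\cN[g]\le\eps^2\int_J\cN[g]$. By \eqref{keyineq} this implies
$\int_{J^c}\cB[g]\le10\eps^2\int_J\cB[g]$. Using Lemmas~\ref{key} and
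\ref{kelvin} and the Cauchy-Schwarz inequality, we find
\[
 (1+10\eps^2)\int_J\cB[f]\,\ge\,\int_\R\cB[g]\,\ge\,
 \frac1{4\ell}\Bigl(\int_JW[g]\Bigr)^2\,\ge\,\frac{(1-\eps^2/2)^2m^2}{4\ell}\,,
\]
which is \eqref{win1}.
\end{proof}

\subsection{Vorticities of arbitrary sign}

The form $\cK$ controls only the radial velocity. The next lemma shows
that it controls the whole velocity if the circulation is bounded.

\begin{lem}\label{static}
For all $L>0$ and $0<\alpha\le1/2$,
\begin{equation}\label{staticineq}
 \int_{\{r<L\}}|u[f]|^2\dd X\,\le\,C\alpha^{-2}L^2\,\cK[f]
 +C\alpha|\log\alpha|\,L\,\|f\|_{L^1(\Omega)}^2\,.
\end{equation}
\end{lem}

\begin{proof}
As in Lemma~\ref{kelvin}, we may assume that $f\in C_c^\infty(\Omega)$.
Let $\zeta$ be a smooth function with $0\le\zeta\le1$, equal to $1$ on
$[0,1]$ and to $0$ on $[2,\infty)$. Let $v$ be the velocity field with
stream function $\zeta(r/L)\psi[f]$, and let $g$ be its vorticity. Then
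$v=u[f]$ for $r<L$, $v_r=\zeta(r/L)u_r[f]$, and $g$ is supported in
$\{r\le2L\}$. Both $v$ and $g$ are $O(|z|^{-3})$ at infinity.

\smallskip\noindent{\em Step 1.} We claim that
$\|g\|_{L^1}\le C\|f\|_{L^1}$. Indeed, with $S=\{L<r<2L\}$,
\[
 |g|\,\le\,|f|+C\1_S\bigl(L^{-2}|\partial_r\psi[f]|+L^{-3}|\psi[f]|\bigr)\,.
\]
Put $d^2=D^2-(z-\bar z)^2$, so that $d\ge\bar r\sin\vartheta$. From
\eqref{Gdef} we get
\[
 \int_\R G\dd z=\frac{r^2\bar r^2}{2}\langle d^{-2}\rangle\le r^2\,,\qquad
 \int_\R|\partial_rG|\dd z\le2r+Cr^2\bar r^2\langle d^{-3}\rangle
 \le2r+Cr^2\int_0^\pi\frac{\dd\vartheta}{d}\,.
\]
Here $d$ is the distance in $\R^2$ from the point with polar coordinates
$(r,\vartheta)$ to a fixed point, so
$\int_L^{2L}\int_0^\pi d^{-1}r\dd\vartheta\dd r\le CL$. Hence
$\int_SG\dd x\le CL^3$ and $\int_S|\partial_rG|\dd x\le CL^2$, uniformly
in $y$. This proves the claim.

\smallskip\noindent{\em Step 2.} Using the unitary Fourier transform in
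$\R^3$, with variable $\xi=(\xi_h,\xi_3)$, we define
\[
 E_\alpha\,=\,\int_{\R^3}\frac{\alpha^2|\xi|^2}{\alpha^2|\xi_h|^2+\xi_3^2}\,
 |\hat v(\xi)|^2\dd\xi\,,\qquad\hbox{so that}\quad E_1=\|v\|_{L^2(\R^3)}^2\,.
\]
Since $v$ has no swirl, the horizontal part $\hat v_h$ is parallel to
$\xi_h$. Together with $\xi\cdot\hat v=0$, this gives
$|\hat v_h|^2=\xi_3^2|\hat v|^2/|\xi|^2$. Therefore, by \eqref{Kineq},
\begin{equation}\label{E1}
 E_1-E_\alpha=\int\frac{(1-\alpha^2)\xi_3^2}{\alpha^2|\xi_h|^2+\xi_3^2}
 |\hat v|^2\dd\xi\,\le\,\frac1{\alpha^2}\int v_r^2\dd X
 \,\le\,\frac{8\pi L^2}{\alpha^2}\,\cK[f]\,.
\end{equation}
On the other hand, $|\xi||\hat v|$ is the modulus of the Fourier
transform of ${\rm curl}\,v$. The multiplier
$\alpha^2(\alpha^2|\xi_h|^2+\xi_3^2)^{-1}$ acts by convolution with
$\frac\alpha{4\pi}(r^2+\alpha^2z^2)^{-1/2}$. By \eqref{Gdef}, it follows
that
\[
 E_\alpha=\alpha\iint g(x)g(y)\sqrt{r\bar r}\,F(s_\alpha)\dd x\dd y\,,\qquad
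 s_\alpha=\frac{(r-\bar r)^2+\alpha^2(z-\bar z)^2}{r\bar r}\,.
\]
As $\alpha^2s_1\le s_\alpha\le s_1$ and $sF'(s)$ is bounded, we have
$|F(s_\alpha)-F(s_1)|\le C|\log\alpha|$. Thus
\begin{equation}\label{E2}
 E_\alpha-\alpha E_1\,\le\,C\alpha|\log\alpha|\,L\,\|g\|_{L^1}^2\,.
\end{equation}
Adding \eqref{E1} and \eqref{E2}, and using Step 1, we obtain
\eqref{staticineq}.
\end{proof}

\section{A priori estimates uniform in the viscosity}\label{sec3}

From now on $\omega$ is an admissible solution. It is continuous in time
with values in $L^1\cap L^4$. By \eqref{BS2}, the velocity is therefore
continuous on $\bar\Omega\times(0,\infty)$, and bounded on compact time
intervals.

\begin{lem}\label{balance}
Let $g$ be either $(1-\mu_a)/2$, or a smooth function of $z$ with
compactly supported derivative. For $0<s<t$,
\begin{equation}\label{bal}
 \Bigl[\int_\Omega g\,\omega\dd x\Bigr]_s^t=\int_s^t\!\!\int_\Omega
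 (u\cdot\nabla g+\nu\cA g)\,\omega\dd x\dd t'
 -2\nu\int_s^t\!\!\int_\R(g\eta)\big|_{r=0}\dd z\dd t'\,,
\end{equation}
where the last term is absent if $\nu=0$. If $\nu>0$, then in addition
\begin{equation}\label{absorb}
 2\nu\int_0^\infty\!\!\int_\R|\eta(0,z,t)|\dd z\dd t\,\le\,M\,.
\end{equation}
\end{lem}

\begin{proof}
For $g\in C_c^\infty(\bar\Omega)$, identity \eqref{bal} is the weak form
of \eqref{omeq}. The boundary term comes from the relation
$\partial_r\omega+\omega/r=2\eta$ at $r=0$.

Let $\zeta$ be as in Lemma~\ref{static} and $\zeta_n=\zeta(\rho_a/n)$.
Then $|\nabla\zeta_n|\le C/n$ and
$|\cA\zeta_n|=n^{-2}|\zeta''(\rho_a/n)|\le C/n^2$. If $\nu>0$, the
smooth function $\eta$ solves
$\partial_t\eta+u\cdot\nabla\eta=\nu(\Delta+\frac2r\partial_r)\eta$. By
convexity, $\beta=\sqrt{\eta^2+\delta^2}-\delta$ is a subsolution of
that equation, so $r\beta$ is a subsolution of \eqref{omeq} with the
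same velocity. Moreover $0\le r\beta\le|\omega|$. Testing against
$\zeta_n$ and letting $n\to\infty$, we get
$2\nu\int_s^t\int\beta|_{r=0}\le M$. The limit $\delta\to0$ gives
\eqref{absorb}.

For $g$ as in the statement, we apply \eqref{bal} to
$g\,\zeta_n(1-\zeta_{1/n})$. The terms containing derivatives of
$\zeta_n$ are $O(1/n)$, because $\omega\in L^1$ and $u$ is bounded. So
are those containing derivatives of $\zeta_{1/n}$, because the
corresponding region has area $O(n^{-2})$ and $|\omega|=O(1/n)$ there.
The other terms converge by dominated convergence. For the boundary term
we use \eqref{absorb}, and for $g=(1-\mu_a)/2$ we use that
$|\nabla g|\le\rho_a^{-1}$ and $\cA g=0$.
\end{proof}

We write $\cB(a,t)$ for $\cB[\omega(t)](a)$, and similarly for $\cN$ and
$W$. Since $\partial_a\mu_a=-r^2/\rho_a^3$, we have $\partial_a\phi=W$.

\begin{prop}\label{HJprop}
If $\omega\ge0$, then for all $a\in\R$ and $0<s<t$,
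\begin{equation}\label{HJ}
 \phi(a,t)+\int_s^t\cB(a,t')\dd t'\,\le\,\phi(a,s)\,,
\end{equation}
with equality if $\nu=0$.
\end{prop}

\begin{proof}
We take $g=(1-\mu_a)/2$ in \eqref{bal}. One checks that
\[
 \partial_r^2\mu_a-\frac1r\partial_r\mu_a=\frac{3r^2(z-a)}{\rho_a^5}
 =-\partial_z^2\mu_a\,,
\]
so that indeed $\cA g=0$. Moreover $g\eta\ge0$ on the axis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Since $\phi\ge0$ and $\phi(a,s)\to\phi(a,0)$ as $s\to0$, inequality
\eqref{HJ} gives $\int_s^\infty\cB(a,t)\dd t\le\phi(a,s)$ for all
$s\ge0$. By Lemmas~\ref{key} and \ref{local}, each of the three terms in
\eqref{morawetz} is bounded by $C\cB(a,t)$. This proves
\eqref{morawetz}.

If $\nu=0$, equality holds in \eqref{HJ}. We show in
Section~\ref{sec41}, using only \eqref{HJ} and Lemma~\ref{key}, that
$\phi(a,t)\to0$ as $t\to\infty$. Hence
$\phi(a,s)=\int_s^\infty\cB\dd t\le\frac52\int_s^\infty\cN\dd t$.
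\end{proof}

For solutions of arbitrary sign, we use the following substitute for
\eqref{HJ}.

\begin{prop}\label{Kprop}
Let $R,T>0$ and $\chi(z)=\zeta(|z|/R)$. Then
\begin{equation}\label{Kest}
 \int_0^T\cK[\chi\omega(t)]\dd t\,\le\,CMR+\frac{CM(M+\nu)T}{R}\,.
\end{equation}
\end{prop}

\begin{proof}
We take $g(z)=\int_{-\infty}^z\chi^2$ in \eqref{bal}. Since
$0\le g\le4R$ and $|\cA g|\le C/R$, we deduce from \eqref{absorb} that
\[
 \int_s^T\!\!\int_\Omega\chi^2\omega u_z\dd x\dd t\,\le\,CMR+C\nu MT/R\,,
 \qquad 0<s<T\,.
\]
Next, by the first inequality in \eqref{BS1},
\[
 \Bigl|\int_\Omega\chi^2\omega u_z\dd x-\cK[\chi\omega]\Bigr|
 \le C\iint|\omega(x)|\,\frac{|\chi(z)-\chi(\bar z)|}{|x-y|}\,|\omega(y)|\dd x\dd y
 \le\frac{CM^2}{R}\,.
\]
As $\cK\ge0$, we can let $s\to0$ to obtain \eqref{Kest}.
\end{proof}

\section{Long-time behavior}\label{sec4}

\subsection{Escape of non-negative vorticity}\label{sec41}

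We start with an elementary observation. Assume that $\Psi$,
$\partial_a\Psi$ and $q$ are continuous on $\R\times(0,\infty)$, and
that $\Psi(a,t)-\Psi(a,s)\le-\int_s^tq(a,t')\dd t'$ whenever $0<s<t$.
Along a line $a=b+ct$, the upper right Dini derivative of $\Psi$ is then
at most $c\,\partial_a\Psi-q$. Consequently
\begin{equation}\label{line}
 \Psi(b+ct,t)\,\le\,\Psi(b+cs,s)+(t-s)\sup\,(c\,\partial_a\Psi-q)\,.
\end{equation}
We also note that $\phi(\cdot,s)\to\phi(\cdot,0)$ locally uniformly as
$s\to0$, because these functions are non-decreasing and the limit is
continuous.

\begin{proof}[Proof of \eqref{hopflax} and \eqref{escape}]
By \eqref{HJ} and \eqref{keyineq}, we can use \eqref{line} with
$\Psi=\phi$ and $q=W^2/32$. Since $cW-W^2/32\le8c^2$, the choice
$c=(a-b)/t$ and the limit $s\to0$ give \eqref{hopflax}.

As $\phi(b,0)\to0$ when $b\to-\infty$, it follows that $\phi(a,t)\to0$
as $t\to\infty$. More precisely, taking $b=-t^{1/4}$, we get
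$\phi(\lambda\sqrt t,t)\le8\lambda^2+o(1)$. In view of \eqref{behind},
this is the last assertion of Theorem~\ref{main2}.

If $\omega_0$ is supported in $\{z\ge0\}$, then
$\phi(-d,0)\le\cI/(4d^2)$ for all $d>0$, by \eqref{tail}. Hence
\[
 \phi(a,t)\,\le\,\frac{16a^2}{t}+\inf_{d>0}\Bigl(\frac{\cI}{4d^2}
 +\frac{16d^2}{t}\Bigr)\,=\,\frac{16a^2}{t}+4\sqrt{\frac\cI t}\,,
\]
which together with \eqref{behind} proves \eqref{escape}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
After translating the solution and enlarging $L$, we may assume that
$\omega_0$ is supported in $\{z\ge0\}$. In this proof, constants depend
on $\omega_0$ and $L$. Let $f_1=\omega(t)\1_{\{\rho_0<2L\}}$ and
$f_2=\omega(t)-f_1$. By \eqref{escape}, $\|f_1\|_{L^1}\le Ct^{-1/2}$ for
$t\ge1$. The maximum principle gives
$\|\eta(t)\|_{L^\infty}\le\|\eta(0)\|_{L^\infty}$, so
$|u[f_1]|\le Ct^{-1/4}$ by \eqref{BS2}. Finally
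$r^2/\rho_0^2=1-\mu_0^2\le2(1-\mu_0)$, hence \eqref{far} and
\eqref{escape} yield $|u[f_2]|\le C\phi(0,t)\le Ct^{-1/2}$ in $B(0,L)$.
\end{proof}

\subsection{Comparison with the Burgers rarefaction wave}

\begin{proof}[Proof of \eqref{burgers}]
We fix $\delta>0$ and $0<\eps<1/2$. Given $T>0$, we put
$H=\delta\sqrt T$ and define
\[
 \Psi(a,t)=\frac1H\int_H^{2H}\frac1{2\ell}\int_{a-\ell}^{a+\ell}
 \phi(b,t)\dd b\dd\ell\,,\qquad
 q(a,t)=\frac1H\int_H^{2H}\frac{\kappa_\eps}2\Bigl(\frac m{2\ell}\Bigr)^2\dd\ell\,,
\]
where $m=m(a,\ell,t)$ is as in Lemma~\ref{window}, with $f=\omega(t)$.
The function $m$ is continuous. By \eqref{HJ} and \eqref{win1}, the pair
$(\Psi,q)$ satisfies the assumptions of \eqref{line}.

For a given $z$, the set of all $\ell\in[H,2H]$ such that
$||z-a|-\ell|\le\eps\ell$ has measure at most $4\eps H$. Averaging
\eqref{win2} over $\ell$, we thus obtain
\[
 \partial_a\Psi\,\le\,\frac1H\int_H^{2H}\frac m{2\ell}\dd\ell
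 +\frac1{2H}\Bigl(5\eps M+\frac{\cI}{\eps^4H^2}\Bigr)\,.
\]
For $c\ge0$, it follows that
\[
 c\,\partial_a\Psi-q\,\le\,\frac{c^2}{2\kappa_\eps}
 +\frac c{2H}\Bigl(5\eps M+\frac{\cI}{\eps^4H^2}\Bigr)\,.
\]
We apply \eqref{line} on the time interval $(0,T]$, with $b=-3H$ and
$c=(\lambda+5\delta)/\sqrt T$. Since $\phi$ is non-decreasing in $a$, we
have $\Psi(b,0)\le\phi(-H,0)$ and
$\Psi(b+cT,T)\ge\phi(\lambda\sqrt T,T)$. Hence
\[
 \phi(\lambda\sqrt T,T)\,\le\,\phi(-\delta\sqrt T,0)
 +\frac{(\lambda+5\delta)^2}{2\kappa_\eps}
 +\frac{\lambda+5\delta}{2\delta}\Bigl(5\eps M+\frac{\cI}{\eps^4\delta^2T}\Bigr)\,.
\]
Letting $T\to\infty$, then $\eps\to0$, and finally $\delta\to0$, we find
that $\phi(\lambda\sqrt T,T)\le\lambda^2/2+o(1)$.

It remains to pass from $\phi$ to the circulation. Let $a=\lambda\sqrt T$.
By \eqref{tail}, we have $\frac12(1-\mu_{a+H})\ge1-\eps^2/4$ in the
region where $z\le a$ and $r\le\eps H$. Therefore
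\[
 \int_{\{z\le\lambda\sqrt T\}}\omega(T)\dd x\,\le\,
 \frac{\phi\bigl((\lambda+\delta)\sqrt T,T\bigr)}{1-\eps^2/4}
 +\frac{\cI}{\eps^2\delta^2T}\,.
\]
Taking the same limits again gives \eqref{burgers}. None of the bounds
involves $\nu$. The proof of Theorem~\ref{main2} is complete.
\end{proof}

\subsection{Local energy decay for vorticities of arbitrary sign}

\begin{proof}[Proof of Theorem~\ref{main3}]
We may assume that $a=0$ and $M>0$. Since the left-hand side of
\eqref{anysign} is non-decreasing in $T$, it is enough to consider
$\tau\ge64$.

We first dispose of small Reynolds numbers. By
\cite[Proposition~5.3]{GS1}, rescaled to viscosity $\nu$ and applied
from time $t/2$, there is a universal $s_0>0$ such that
\[
 \|\omega(t)\|_{L^{4/3}(\Omega)}\,\le\,CM(\nu t)^{-1/4}
 \qquad\hbox{if }M\le s_0\nu\,.
\]
In that case \eqref{BS1} and H\"older's inequality give
\[
 \int_0^T\!\!\int_{B(0,L)}|u|^2\dd X\dd t\le CL^2\int_0^T\|u\|_{L^4(\Omega)}^2\dd t
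 \le CL^2M^2\sqrt{T/\nu}\le CML^3\tau^{1/2}\,.
\]

Assume now that $0\le\nu\le M/s_0$. We choose
$R=\sqrt{MT}=L\tau^{1/2}\ge8L$ in Proposition~\ref{Kprop}, so that
$\int_0^T\cK[\chi\omega]\dd t\le CMR$. The vorticity $(1-\chi)\omega$ is
supported in $\{|z|\ge R\}$. By \eqref{BS1}, it therefore generates in
$B(0,L)$ a velocity of size at most $CM/R$. Applying Lemma~\ref{static}
to $\chi\omega(t)$ and integrating in time, we obtain
\begin{align*}
 \int_0^T\!\!\int_{B(0,L)}|u|^2\dd X\dd t\,&\le\,
 C\Bigl(\frac{L^3M^2T}{R^2}+\frac{L^2MR}{\alpha^2}
 +\alpha|\log\alpha|\,LM^2T\Bigr)\\
 &=\,CML^3\Bigl(1+\frac{\tau^{1/2}}{\alpha^2}+\alpha|\log\alpha|\,\tau\Bigr)\,.
\end{align*}
The choice $\alpha=\tau^{-1/6}\le1/2$ gives \eqref{anysign}.
\end{proof}

\end{document}
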